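\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[De Giorgi's problem for two-well systems]{De Giorgi's problem for two-well Allen--Cahn systems: a topological criterion and its undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

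\begin{abstract}
We determine when all bounded entire minimizers $u:\R^3\to\R^m$ of a two-well Allen--Cahn system are one-dimensional. If the minimal heteroclinic connections form, modulo translations, a Morse--Bott manifold $\cM$, this happens if and only if $\cM$ is connected and simply connected. Consequently no algorithm decides De Giorgi's problem in $\R^3$ for polynomial potentials. The proof uses a flatness theorem that needs no hypothesis on the connections: if $n\le7$ and $W\sim|u-a_\pm|^\alpha$ near the wells, $0<\alpha\le2$, then the diffuse interface of an entire minimizer in $\R^n$ lies in a region $\{|x\cdot\nu|\le C\log(2+|x|)\}$.
\end{abstract}
\maketitle

\section{Introduction and description of the main results}

We are concerned with the elliptic system
\begin{equation}\label{EL}
\Delta u-W_u(u)=0,\qquad u:\R^n\to\R^m,\quad n\ge2,
\end{equation}
for a potential $W\ge0$ with exactly two zeros, $\{W=0\}=A=\{a_-,a_+\}$. The associated energy is
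\[
J_D(v)=\int_D\Big(\frac12|\na v|^2+W(v)\Big)\,dx .
\]
As in \cite{AGZ}, an \emph{entire minimizer} is a map $u\in W^{1,2}_{loc}\cap L^\infty$ such that $J_D(u+v)\ge J_D(u)$ for all bounded Lipschitz sets $D$ and all $v\in W^{1,2}_0(D)\cap L^\infty(D)$. A \emph{connection} is a minimizer of $J_\R$ among the maps $U:\R\to\R^m$ with $U(\pm\infty)=a_\pm$. We write $\cZ$ for the set of connections and $\sigma$ for their energy. A map is \emph{one-dimensional} if it depends only on $x\cdot\nu$ for some unit vector $\nu$. De Giorgi's problem for minimizers asks whether the following holds:
\begin{equation}\tag{$\mathrm{DG}_n$}
\textit{every entire minimizer $u:\R^n\to\R^m$ is one-dimensional.}
\end{equation}

For the scalar Allen--Cahn equation, $(\mathrm{DG}_n)$ is true for $n\le7$ by Savin's theorem \cite{Savin,Wang} and false for $n\ge8$ \cite{LWW}. For the companion problem on monotone solutions see \cite{GG,AC,dPKW} and the recent preprint \cite{OAI}.

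For $m\ge2$ the answer depends on $W$. With three wells there are triple junctions \cite{AG,SS}. With two wells, a pair of distinct isolated connections can be joined by a planar double layer \cite{ABG,Sch,MS2}, and layered solutions in $\R^3$ are constructed in \cite{AM}. In the other direction, rigidity has been proved for symmetric minimizers \cite{AF} and for planar minimizers \cite{Fusco,SS}, with uniqueness or finiteness assumptions on the connections. These results suggest that $(\mathrm{DG}_n)$ is a matter of uniqueness of the connection. We show that in the physical dimension it is a matter of topology.

Our hypotheses are the following.
\begin{enumerate}
\item[H1.] $W\in C(\R^m,[0,\infty))\cap C^2(\R^m\setminus A)$ vanishes exactly on $A$. There is $M>|a_\pm|$ such that $W(su)\ge W(u)$ for $|u|=M$ and $s\ge1$.
\item[H2.] Either $0<\alpha<2$ and $W(u)=|u-a_\pm|^\alpha g_\pm(u)$ near $a_\pm$, with $g_\pm$ positive and $C^2$; or $\alpha=2$, $W$ is smooth and $W_{uu}(a_\pm)$ is positive definite.
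\item[H3.] (Morse--Bott condition, for $\alpha=2$.) There are a closed smooth manifold $\cM$, possibly disconnected, and connections $U_\theta$, $\theta\in\cM$, such that
\[
(\theta,\tau)\mapsto U_{\theta,\tau}:=U_\theta(\cdot-\tau)
\]
is a bijection of $\cM\times\R$ onto $\cZ$. It is smooth as a map into the affine space modelled on $W^{1,2}(\R,\R^m)$, and at every point its differential is an isomorphism onto the kernel of $-\frac{d^2}{dt^2}+W_{uu}(U_{\theta,\tau})$.
\end{enumerate}
When $\cM$ is finite, H3 is the usual nondegeneracy assumption \cite{Sch,Fusco}.

\begin{theorem}\label{main}
Assume H1, H2 with $\alpha=2$, and H3. Then
\begin{enumerate}
\item $(\mathrm{DG}_2)$ holds if and only if $\cM$ is connected;
\item $(\mathrm{DG}_3)$ holds if and only if $\cM$ is connected and simply connected.
\end{enumerate}
\end{theorem}

The manifold $\cM$ can be complicated even when $W$ is a polynomial, and this has the following consequence.

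\begin{corol}\label{undec}
There is no algorithm which, given a polynomial $W\in\mathbb Q[u_1,\dots,u_7]$ that satisfies H1--H3 and $(\mathrm{DG}_2)$, decides whether $(\mathrm{DG}_3)$ holds.
\end{corol}

The first step towards Theorem \ref{main} is a result on the position of the interface. It does not use H3, and it covers the subquadratic wells of \cite{AGZ}.

\begin{definition}
For $\gamma>0$ let $I_\gamma=\{x:\dist(u(x),A)\ge\gamma\}$, and let $I_0=\{x:u(x)\notin A\}$. These sets are called the diffuse interface.
\end{definition}

\begin{theorem}\label{flat}
Assume H1, H2 and $n\le7$, and let $u$ be a nonconstant entire minimizer. There is a unit vector $\nu$ such that, for every $\gamma>0$,
\[
I_\gamma\subset\{|x\cdot\nu|\le C_\gamma\log(2+|x|)\},\qquad
\int_{B_r}\big(|\na u|^2-|\pa_\nu u|^2\big)\,dx\le Cr^{n-2}\quad(r\ge1).
\]
If $\alpha<2$, the inclusion also holds for $I_0$, and hence for the free boundary $\pa I_0$.
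\end{theorem}

\begin{rmk}
Section \ref{s:poly} gives explicit polynomial potentials with $\cM=S^2\times S^2$ and with $\cM=S^1\times S^3$. For the first, $(\mathrm{DG}_3)$ holds although there is a four-parameter family of connections. For the second, $(\mathrm{DG}_2)$ holds and $(\mathrm{DG}_3)$ fails. We do not obtain a criterion for $n\ge4$, and we do not know whether the logarithm in Theorem \ref{flat} is needed.
\end{rmk}

Several tools are borrowed. The excess is built on the Modica--Mortola calibration, like the relative entropy of \cite{FLS}. Smoothing the height function to obtain a competitor is De Giorgi's idea for minimal boundaries \cite{Giusti}; see \cite{Wang} for excess decay in the scalar equation. Simple connectivity enters through the extension theorem of Hardt and Lin \cite{HL}. The use of the Pohozaev identity follows \cite{BBH}, and the passage from group presentations to real algebraic hypersurfaces is a device used by Nabutovsky \cite{Nab}.

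Section \ref{s:pre} collects known estimates and defines the excess. In Section \ref{s:flat} we show that the height of the interface is harmonic up to an error bounded by the excess, and we deduce Theorem \ref{flat}. Sections \ref{s:rigid} and \ref{s:exist} prove the two directions of Theorem \ref{main}. Corollary \ref{undec} is proved in Section \ref{s:poly}.

\section{Known estimates and the excess}\label{s:pre}

Throughout, $d=n-1$ and $x=(y,t)\in\R^d\times\R$. Balls of $\R^d$ are denoted by $D_r$, and $\|\cdot\|$ is the norm of $L^2(\R)$ in the variable $t$. In Sections \ref{s:pre}--\ref{s:rigid} the constants $c,C$ depend only on $n$, $W$ and $\|u\|_{L^\infty}$.

We first recall some standard facts. For (1)--(3) see \cite[Chapter 5]{AFS} and \cite[Sections 2--3]{AGZ}; the density estimate goes back to \cite{CC}. Statement (4) is the $\Gamma$-convergence theorem of \cite{FT,Baldo} applied to minimizers.

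\begin{proposition}\label{known}
Assume H1, H2 and let $u$ be an entire minimizer. For a small $\gamma>0$, fixed from now on, and for $a\in A$, the following hold.
\begin{enumerate}
\item $u\in C^1$, $|\na u|\le C$, and $J_{B_r(x)}(u)\le Cr^d$ for $r\ge1$. The stress tensor
\[
T_{ij}=\pa_iu\cdot\pa_ju-\delta_{ij}\big(\tfrac12|\na u|^2+W(u)\big)
\]
is divergence free.
\item If $|u(x)-a|\ge\gamma$, then $|B_r(x)\cap\{|u-a|>\gamma/2\}|\ge cr^n$ for $r\ge1$.
\item If $|u-a|\le\gamma$ on $B_r(x)$, then $|u(x)-a|+|\na u(x)|\le Ce^{-cr}$. If moreover $\alpha<2$ and $r\ge C$, then $u(x)=a$.
\item If $r_k\to\infty$ and $x_k\in\R^n$, a subsequence of $u(x_k+r_k\,\cdot)$ converges in $L^1_{loc}$ to $a_+\chi_E+a_-\chi_{E^c}$, where $E$ minimizes perimeter in $\R^n$. The rescaled energy measures converge weakly to $\sigma|D\chi_E|$.
\end{enumerate}
\end{proposition}

Let $d_W$ be the distance on $\R^m$ with line element $\sqrt{2W}\,|du|$. Connections exist and $\sigma=d_W(a_-,a_+)$ \cite{MS1}. They are entire minimizers on $\R$, so they converge exponentially by (3). Set
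\[
S(u)=\min\{d_W(a_-,u),\sigma\}.
\]
Then $S(a_-)=0$, $S(a_+)=\sigma$, and the local Lipschitz constant of $S$ at $u$ is at most $\sqrt{2W(u)}$. For $U\in\cZ$ the inequalities $\sigma=\int(S\circ U)'\le\int\sqrt{2W(U)}\,|U'|\le J_\R(U)$ are equalities, so
\begin{equation}\label{equi}
(S\circ U)'=|U'|^2=2W(U).
\end{equation}

Let $v$ be a Lipschitz map. At almost every point, $|\pa_z(S\circ v)|\le\sqrt{2W(v)}\,|\pa_zv|$ for all directions $z$. Hence there is a vector $\xi$ in the range of $\na v$ with $|\xi|^2\le2W(v)$ and $\pa_j(S\circ v)=\xi\cdot\pa_jv$. For a unit vector $\nu$ we define the \emph{excess density}
\begin{equation}\label{exc}
\begin{split}
e_\nu(v)&:=\tfrac12|\na v|^2+W(v)-\pa_\nu(S\circ v)\\
&\phantom{:}=\tfrac12|\na v-\xi\otimes\nu|^2+\big(W(v)-\tfrac12|\xi|^2\big)\ \ge0 .
\end{split}
\end{equation}
The term $\pa_\nu(S\circ v)$ is a divergence, so an entire minimizer $u$ also minimizes $\int e_\nu$, for every $\nu$. Put
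\[
\cE(x_0,r,\nu)=r^{-d}\int_{B_r(x_0)}e_\nu(u)\,dx .
\]
By \eqref{exc} and Proposition \ref{known}(1),
\begin{equation}\label{rot}
\cE(x_0,r,\nu')\le2\cE(x_0,r,\nu)+C|\nu-\nu'|^2\qquad(r\ge1).
\end{equation}

We shall use two pointwise inequalities. For $p,q$ in a bounded subset of $\R^m$ and $\lambda\in[0,1]$,
\begin{gather}
\min\{S(p),\sigma-S(p)\}\le CW(p),\label{pt1}\\
|p-q|^2+W(\lambda p+(1-\lambda)q)\le C\big(W(p)+W(q)+|S(p)-S(q)|\big).\label{pt2}
\end{gather}
The first holds because $d_W(a,p)\le C|p-a|^{1+\alpha/2}$ and $1+\alpha/2\ge\alpha$. The second follows from H2 when $p$ and $q$ are near the same well. In all other cases its right side is bounded below by a positive constant.

\section{Decay of the excess and flatness of the diffuse interface}\label{s:flat}

In this section we assume only H1 and H2, and $u$ is an entire minimizer.

\begin{lemma}\label{confine}
For each $\mu\in(0,\frac1{20})$ there are $\e_0,r_0>0$ with the following property. If $x_0\in I_\gamma$, $r\ge r_0$ and $\cE(x_0,r,\nu)\le\e_0$, then
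\[
|u-a_\pm|<\gamma\quad\text{in }B_{3r/4}(x_0)\cap\{\pm(x-x_0)\cdot\nu\ge\mu r\}.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(x_k,r_k,\nu_k)$ with $r_k\to\infty$, $\nu_k\to\nu$ and excess tending to zero. Let $E$ be given by Proposition \ref{known}(4). Then $|D\chi_E|=\pa_\nu\chi_E$ in $B_1$, so $E$ agrees in $B_1$ with a half-space $\{x\cdot\nu>s\}$. The density estimate at $x_k$, applied to both wells, gives $s=0$. The density estimate at the points where the conclusion fails now contradicts the $L^1$ convergence.
\end{proof}

Fix a smooth radial mollifier $\eta\ge0$ supported in $D_1$, and write $\eta_\ell=\ell^{-d}\eta(\cdot/\ell)$ and $h_\ell=h*\eta_\ell$. The field
\[
K_\ell(y)=\frac{y}{|S^{d-1}|\,|y|^d}\Big(1-\int_{D_{|y|}}\eta_\ell\Big)
\]
is the gradient of a function supported in $\overline D_\ell$, and $\di K_\ell=\delta_0-\eta_\ell$. Therefore
\begin{equation}\label{kernel}
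\Delta h=\di F\quad\Longrightarrow\quad h-h_\ell=K_\ell*F
\end{equation}
at distance at least $\ell$ from the boundary of the domain. Moreover
\begin{equation}\label{kernel2}
|K_\ell(y)|\le C|y|^{1-d}\chi_{D_\ell}(y),\qquad|\na(K_L-K_\ell)|\le C\ell^{-d}\chi_{D_L}\quad(\ell<L).
\end{equation}

\begin{lemma}\label{decay}
There are $\kappa\in(0,\frac1{12})$ and $\e_1,r_1,C_1>0$ with the following property. If $x_0\in I_\gamma$, $r\ge r_1$ and $\e:=\cE(x_0,r,\nu)\le\e_1$, then there is a unit vector $\nu'$ with
\[
|\nu'-\nu|^2\le C_1\e,\qquad\cE(x_0,\kappa r,\nu')\le\frac\e2+\frac{C_1}r .
\]
\end{lemma}

\begin{proof}
Take $x_0=0$ and $\nu=e_n$, and put $\delta=\e+1/r$ and $b=r/4$. We choose first $\kappa$, then $\mu$, then $\e_1$ and $r_1$. The constants $C$ below do not depend on these choices. We may assume that Lemma \ref{confine} applies and that $\mu r,\kappa r\ge1$. By Proposition \ref{known}(3),
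\begin{equation}\label{tail}
|u-a_\pm|+|\na u|\le Ce^{-c(|t|-\mu r)}\qquad\text{for }y\in D_{r/2},\quad\mu r\le\pm t\le b .
\end{equation}

\emph{Step 1: the height is almost harmonic.} For $y\in D_{r/2}$ define
\[
h(y)=b-\frac1\sigma\int_{-b}^bS(u(y,t))\,dt,\qquad\bar e(y)=\int_{-b}^be_\nu(u)(y,t)\,dt .
\]
Then $\int_{D_{r/2}}\bar e\le\e r^d$, and $|h|\le\mu r+C$ by \eqref{tail}. We have $\sigma\na h=-\int\xi\cdot\na_yu\,dt$. Since $|\xi|^2\le2W(u)$ and $|\na_yu|^2\le2e_\nu(u)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{gradh}
\int_{D_{r/2}}|\na h|\le C\sqrt\e\,r^d .
\end{equation}
Integrating $\sum_j\pa_jT_{nj}=0$ in $t$, we obtain
\begin{equation}\label{harm}
\sigma\Delta h=\di\int_{-b}^b(\pa_tu-\xi)\cdot\na_yu\,dt+T_{nn}(y,b)-T_{nn}(y,-b).
\end{equation}
By \eqref{exc}, the vector field on the right is bounded pointwise by $\bar e$. The last two terms are $O(e^{-cr})$, and we write them as $\pa_1$ of their primitive in $y_1$. Thus $\Delta h=\di F$ with $\int_{D_{r/2}}|F|\le C\delta r^d$.

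Let $g=h_{\mu r}$. By \eqref{kernel} and \eqref{kernel2},
\begin{equation}\label{hg}
\int_{D_b}|h-g|\le C\mu\delta r^{d+1},\qquad\sup_{D_b}|\na g-\na h_b|\le C\mu^{-d}\delta .
\end{equation}
By \eqref{gradh}, $|\na h_b|+r|\na^2h_b|\le C\sqrt\e$ on $D_b$. Set $p=\na h_b(0)$ and $\nu'=(-p,1)/\sqrt{1+|p|^2}$. Then $|\nu'-\nu|\le C\sqrt\e$, and
\begin{equation}\label{slope}
|(-\na g,1)-\nu'|\le|\na g-p|+|p|^2\le C\kappa\sqrt\delta+C\mu^{-d}\delta\qquad\text{on }D_{3\kappa r}.
\end{equation}
In particular we may assume $|\na g|\le1$ there.

\emph{Step 2: comparison of the fibres.} Fix $U\in\cZ$ and let $V(y,t)=U(t-g(y))$. We claim that for $y\in D_b$
\begin{equation}\label{fibre}
\int_{-b}^b|S(u)-S(V)|\,dt\le C\big(1+|h-g|+\mu r\,\bar e\big).
\end{equation}
Since $\int|S(V)-\sigma\chi_{\{t>g\}}|\,dt\le C$, it suffices to show that $s(t)=S(u(y,t))$ satisfies $\int|s-\sigma\chi_{\{t>h\}}|\,dt\le C(1+\mu r\bar e)$. If $\bar e(y)>\sigma/4$, this follows from \eqref{tail}.

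Suppose that $\bar e(y)\le\sigma/4$, and pick $t_0$ with $s(t_0)=\sigma/2$. Since $e_\nu(u)\ge|s'|-s'$, we have $s\ge\sigma/4$ for $t>t_0$ and $s\le3\sigma/4$ for $t<t_0$. Hence $|s-\sigma\chi_{\{t>t_0\}}|\le3\min\{s,\sigma-s\}$. By \eqref{pt1}, the integral of this function is at most $C\int W(u)\,dt\le C(\sigma+\bar e)\le C$. It follows that $|h-t_0|\le C$, and the claim is proved.

\emph{Step 3: the competitor.} By \eqref{hg} and averaging, there is $\rho\in(\kappa r,2\kappa r)$ such that the shell $\mathcal A=D_{\rho+1}\setminus D_\rho$ satisfies
\[
\int_{\mathcal A}\big(|h-g|+\mu r\,\bar e\big)\le C\mu\kappa^{-1}\delta r^d .
\]
Let $Z=D_{\rho+1}\times(-b,b)$. Take a cut-off $\zeta$ that vanishes on $\pa Z$, equals $1$ on $D_\rho\times(1-b,b-1)$, and has bounded gradient. Set $v=\zeta V+(1-\zeta)u$.

Where $\zeta=1$, \eqref{equi} gives
\[
e_{\nu'}(v)=\tfrac12|U'(t-g)|^2\,|(-\na g,1)-\nu'|^2 .
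\]
Elsewhere we use $e_{\nu'}(v)\le|\na v|^2+2W(v)$. The two caps contribute $O(r^de^{-cr})$. By \eqref{pt2} and \eqref{fibre}, the fibre over a point of $\mathcal A$ contributes at most $C(1+|h-g|+\mu r\bar e)$. Minimality and \eqref{slope} therefore give
\[
\int_Ze_{\nu'}(u)\le C(\kappa r)^d\big(\kappa^2\delta+\mu^{-2d}\delta^2\big)+C\mu\kappa^{-1}\delta r^d+Cr^{d-1}.
\]
Since $B_{\kappa r}\subset Z$,
\[
\cE(0,\kappa r,\nu')\le C\big(\kappa^2+\mu\kappa^{-d-1}+\mu^{-2d}\delta\big)\delta+C\kappa^{-d}r^{-1}.
\]
Choosing the parameters in the stated order makes the coefficient of $\delta$ at most $\frac12$.
\end{proof}

We now iterate this lemma, starting from infinity.

\begin{proposition}\label{global}
Let $n\le7$ and let $u$ be nonconstant. After a rotation, the functions
\[
h(y)=\int_\R\Big(\chi_{\{t>0\}}-\frac{S(u)}\sigma\Big)dt,\qquad\bar e(y)=\int_\R e_{e_n}(u)\,dt
\]
are well defined on $\R^d$, and the following hold.
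\begin{enumerate}
\item $|u-a_\pm|+|\na u|\le Ce^{-c|t-h(y)|}$ for $\pm(t-h(y))\ge0$. If $\alpha<2$, then $u=a_\pm$ for $\pm(t-h(y))\ge C$.
\item $\bar e\le C$ and $|\na h|^2\le C\bar e$.
\item $\displaystyle\omega(r):=\sup_{y}\,r^{1-d}\int_{D_r(y)}\bar e\le C$ for $r\ge1$.
\item If $|y-y'|\le\ell$ and $\ell\ge1$, then $\displaystyle|h(y)-h(y')|\le C+C\sum_{1\le2^j\le2\ell}\omega(2^j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{known}(3), $I_\gamma\ne\varnothing$. Take a blow-down $E$ along $R_k\to\infty$ with fixed centre. The density estimate gives $0\in\pa E$, so $E$ is a half-space by Simons' theorem \cite{Giusti}. Rotate so that $E=\{t>0\}$. By Proposition \ref{known}(4), $\beta_k:=\cE(x_0,R_k,e_n)\to0$ for every fixed $x_0$.

Let $x_0\in I_\gamma$ and $\rho_j=\kappa^jR_k$. There is a constant $r_2$ such that, for large $k$, Lemma \ref{decay} can be applied repeatedly as long as $\rho_j\ge r_2$. It gives vectors $\nu_j$ with
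\[
\cE(x_0,\rho_j,\nu_j)\le2^{-j}\beta_k+\frac{C_1}{\rho_j},\qquad|\nu_j-e_n|\le C\sqrt{\beta_k}+\frac{C}{\sqrt{\rho_j}} .
\]
By \eqref{rot}, $\cE(x_0,r,e_n)\le C\beta_k+C/r$ for $r_2\le r\le R_k$. Letting $k\to\infty$,
\begin{equation}\label{1/r}
\cE(x_0,r,e_n)\le C/r\qquad\text{for all }x_0\in I_\gamma,\ r\ge r_2 .
\end{equation}
Lemma \ref{confine} now applies at all large scales. Hence, for every $(y_0,t_0)\in I_\gamma$,
\begin{equation}\label{cone}
|u-a_\pm|<\gamma\quad\text{in }\{\pm(t-t_0)\ge|y-y_0|+C\}.
\end{equation}
In particular, the vertical line over any $y$ contains a point $(y,t_y)\in I_\gamma$. Applying \eqref{cone} at that point, together with Proposition \ref{known}(3), we get (1) with $t_y$ in place of $h(y)$. Then $|h(y)-t_y|\le C$, and (1) follows. Statement (2) follows from (1) and $\sigma\na h=-\int\xi\cdot\na_yu\,dt$. Since $|t_y-t_{y'}|\le|y-y'|+C$, statement (3) follows from \eqref{1/r} and (1).

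The computation \eqref{harm}, now on whole lines, gives $\Delta h=\di F$ on $\R^d$ with $|F|\le\bar e/\sigma$. Decomposing $K_\ell$ dyadically in \eqref{kernel},
\[
|h-h_\ell|\le C+C\sum_{1\le2^j\le2\ell}\omega(2^j).
\]
By \eqref{kernel2} and (3), $|\na h_L-\na h_{2L}|\le C/L$ for $L\ge1$. By (2) and (3), $\na h_L\to0$ as $L\to\infty$. Hence $|\na h_\ell|\le C/\ell$, and (4) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
By (3) and (4), $|h(y)-h(0)|\le C\log(2+|y|)$, so the inclusions follow from (1). The integral bound follows from (3) and $|\na_yu|^2\le2e_{e_n}(u)$.
\end{proof}

\section{One-dimensional symmetry in the simply connected case}\label{s:rigid}

From now on $\alpha=2$ and H3 holds. For $w:\R\to\R^m$ with limits $a_\pm$, put $\cW(w)=J_\R(w)-\sigma\ge0$. Let $u$ be a nonconstant entire minimizer with $n\le3$, in the coordinates of Proposition \ref{global}, and write $u(y)=u(y,\cdot)$. Then
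\begin{equation}\label{ebar}
\bar e(y)=\tfrac12\|\na_yu(y)\|^2+\cW(u(y)).
\end{equation}
The next lemma is the usual consequence of nondegeneracy; compare \cite{Sch}.

\begin{lemma}\label{coercive}
For every $y$ there is $(\theta,\tau)\in\cM\times\R$ with
\[
|\tau-h(y)|\le C,\qquad\|u(y)-U_{\theta,\tau}\|^2\le C\,\cW(u(y)).
\]
\end{lemma}

\begin{proof}
The maps $w=u(y,\cdot+h(y))$ have uniform exponential tails and bounded second derivatives. They therefore lie in a compact subset $\mathcal K$ of the affine $W^{1,2}$ space. The $W^{1,2}$-nearest points $U_{\theta,\tau}$ to elements of $\mathcal K$ have bounded $\tau$. So it suffices to show that $\dist_{W^{1,2}}(w,\cZ)^2\le C\cW(w)$ on $\mathcal K$.

If this fails along a sequence $w_k$, then $\cW(w_k)\to0$, and we may assume $w_k\to U\in\cZ$. Let $U_k\in\cZ$ be nearest to $w_k$, and let $z_k$ be $w_k-U_k$ normalized in $W^{1,2}$. Then $z_k\perp T_{U_k}\cZ$, and Taylor's formula gives
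\[
Q(z_k):=\int_\R|z_k'|^2+W_{uu}(U)z_k\cdot z_k\,dt\to0 .
\]
The form $Q$ is nonnegative, and $W_{uu}(U(t))$ is uniformly positive definite for large $|t|$. Hence any weak limit $z$ of $z_k$ is nonzero and satisfies $Q(z)=0$. By H3, $z\in T_U\cZ$. This contradicts $z\perp T_U\cZ$.
\end{proof}

We also need the following case of \cite[Theorem 6.2]{HL}. Let $\cM\subset\R^N$ be a closed, connected, simply connected submanifold. Then every Lipschitz loop $\pa D_\rho\to\cM$ has an extension in $W^{1,2}(D_\rho,\cM)$ whose Dirichlet integral is at most $C(\cM)$ times that of its harmonic extension in $\R^N$.

\begin{lemma}\label{compare}
Let $n=3$, and let $\cM$ be connected and simply connected. For discs with any fixed centre, $G(\rho)=\int_{D_\rho}\bar e$ satisfies
\[
G(\rho)\le C\Big(1+\osc_{\pa D_\rho}h\Big)\sqrt{\rho\,G'(\rho)}\qquad(\rho\ge2).
\]
\end{lemma}

\begin{proof}
Parametrize $\pa D_\rho$ by arclength $s$, and let $w(s)$ be the fibre of $u$ over the point $s$.

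\emph{Step 1: a nearby loop of connections.} Divide the circle into consecutive arcs $\Gamma_i$ with lengths in $[1,2]$. In the middle third of $\Gamma_i$ choose $s_i$ with $\bar e(s_i)\le3\int_{\Gamma_i}\bar e$, and let $(\theta_i,\tau_i)$ be given by Lemma \ref{coercive} at $s_i$. Put $G_i=\int_{\Gamma_i\cup\Gamma_{i+1}}\bar e$. By \eqref{ebar}, $\|w(s)-w(s_i)\|^2\le CG_i$ for $s\in[s_i,s_{i+1}]$. Hence
\[
\|U_{\theta_i,\tau_i}-U_{\theta_{i+1},\tau_{i+1}}\|^2\le CG_i .
\]
Also $|\tau_i-\tau_{i+1}|\le C$, because $h$ is Lipschitz. The map $(\theta,\tau)\mapsto U_{\theta,\tau}$ is an injective immersion for the $L^2$ norm, and $\cM$ is compact and connected. So this map is bi-Lipschitz on $\cM\times[-C,C]$. By translation invariance,
\[
\dist_{\cM}(\theta_i,\theta_{i+1})^2+|\tau_i-\tau_{i+1}|^2\le CG_i .
\]
Join consecutive points by shortest geodesics with constant speed. We obtain a Lipschitz loop $(\theta(s),\tau(s))$ with $|\tau-h|\le C$ and
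\begin{equation}\label{loop}
\int_{\pa D_\rho}\Big(|\theta'|^2+|\tau'|^2+\|w-U_{\theta,\tau}\|^2\Big)\,ds\le CG'(\rho).
\end{equation}

\emph{Step 2: the collar.} On $D_\rho\setminus D_{\rho-1}$ let $v=\lambda w(s)+(1-\lambda)U_{\theta(s),\tau(s)}$, where $\lambda$ increases linearly in the radial variable from $0$ to $1$. Since $W_{uu}$ is bounded on bounded sets,
\[
\cW(v)\le\cW(w)+C\|w-U_{\theta,\tau}\|^2 .
\]
By \eqref{loop}, the integral of $\frac12\|\na_yv\|^2+\cW(v)$ over the collar is at most $CG'(\rho)$. Since $\bar e\le C$, this is at most $C\sqrt{\rho\,G'(\rho)}$.

\emph{Step 3: the interior.} By Fourier series, the harmonic extension of a function $f$ on a circle of radius $\rho$ has Dirichlet integral at most $C\osc f\,(\rho\int|f'|^2)^{1/2}$. Transfer the loop radially to $\pa D_{\rho-1}$. Extend $\tau$ harmonically, and extend $\theta$ by the theorem of Hardt and Lin. Set $v(y)=U_{\theta(y),\tau(y)}$ in $D_{\rho-1}$. Then $\cW(v)=0$, and by \eqref{loop}
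\[
\int_{D_{\rho-1}}\|\na_yv\|^2\le C\int_{D_{\rho-1}}\big(|\na\theta|^2+|\na\tau|^2\big)\le C\Big(1+\osc_{\pa D_\rho}h\Big)\sqrt{\rho\,G'(\rho)} .
\]

The map $v-u$ is bounded and belongs to $W^{1,2}_0(D_\rho\times\R)$. Cutting it off at large $|t|$ and using minimality, we get $J_{D_\rho\times\R}(u)\le J_{D_\rho\times\R}(v)$. Subtracting $\sigma|D_\rho|$ from both sides gives the lemma.
\end{proof}

\begin{theorem}[First half of Theorem \ref{main}]\label{rigid}
If $\cM$ is connected, then $(\mathrm{DG}_2)$ holds. If $\cM$ is also simply connected, then $(\mathrm{DG}_3)$ holds.
\end{theorem}

\begin{proof}
Let $n=3$. We apply Lemma \ref{compare} twice. For $r\ge2$, Proposition \ref{global}(3) gives $\rho\in(r,2r)$ with $\rho\,G'(\rho)\le2G(2r)\le Cr$. Since $\osc_{\pa D_\rho}h\le C\log r$, the lemma yields $G(r)\le C\sqrt r\log r$, whatever the centre. Thus $\sum_j\omega(2^j)<\infty$, and $h$ is bounded by Proposition \ref{global}(4).

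The lemma now reads $G(\rho)^2\le C\rho\,G'(\rho)$ for all $\rho\ge2$. If $G(\rho_0)>0$ for some $\rho_0\ge2$, integration gives $1/G(\rho_0)\ge c\int_{\rho_0}^\infty d\rho/\rho=\infty$. Hence $\bar e\equiv0$, and $\na_yu=0$ by \eqref{ebar}.

Let $n=2$. Then $\int_\R\bar e<\infty$, so there are $\rho_k\to\infty$ with $\bar e(\pm\rho_k)\to0$. Apply Lemma \ref{coercive} at $\pm\rho_k$ and interpolate over unit collars, as in Step 2. In between, join the two resulting points of $\cM\times\R$ by a geodesic. This gives
\[
\int_{-\rho_k}^{\rho_k}\bar e\le C\big(\bar e(\rho_k)+\bar e(-\rho_k)\big)+C\frac{\log^2\rho_k}{\rho_k}\to0 ,
\]
so again $\bar e\equiv0$.
\end{proof}

\section{Existence of minimizers that are not one-dimensional}\label{s:exist}

\begin{theorem}[Second half of Theorem \ref{main}]\label{exist}
Let $d\in\{1,2\}$. If $(\mathrm{DG}_{d+1})$ holds, then every smooth map $f:S^{d-1}\to\cM$ is null-homotopic.
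\end{theorem}

The trivial extension of a planar minimizer is a minimizer in $\R^3$, so $(\mathrm{DG}_3)$ implies $(\mathrm{DG}_2)$. Theorems \ref{rigid} and \ref{exist} therefore prove Theorem \ref{main}.

\begin{proof}
\emph{Step 1: minimizers in cylinders.} Let $\Omega_R=D_R\times\R$. Fix $U_*\in\cZ$, and minimize $J_{\Omega_R}$ among the maps in $U_*(t)+W^{1,2}(\Omega_R)$ that equal $U_{f(y/R)}(t)$ on $\pa\Omega_R$. A minimizer $u_R$ exists by the Poincar\'e inequality on $D_R$. By H1, projection onto $\overline B_M$ lowers the energy of any map that leaves this ball. So connections, and then $u_R$, take values in $\overline B_M$. By elliptic regularity, $u_R$ is smooth up to the boundary with bounds independent of $R\ge1$, and $u_R-U_*\in W^{2,2}(\Omega_R)$. In particular $u_R\to a_\pm$ as $t\to\pm\infty$, uniformly in $y$.

Apply the stress tensor to the field $(y,0)$ and integrate over $\Omega_R$. We have $\cW(u_R)=0$ on $\pa D_R$, and the terms with $\sigma$ cancel because $d\,|D_R|=R\,|\pa D_R|$. The result is
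\[
\frac R2\int_{\pa D_R}\|\pa_\rho u_R\|^2+d\int_{D_R}\cW(u_R)
=\frac R2\int_{\pa D_R}\|\pa_su_R\|^2+\Big(1-\frac d2\Big)\int_{D_R}\|\na_yu_R\|^2 .
\]
Here $\pa_\rho$ and $\pa_s$ are the normal and tangential derivatives in $y$. For $d=2$ the right side is a constant determined by $f$. For $d=1$ there is no tangential term, and the last term is bounded, by comparison with a map that passes from one connection to the other over a unit interval. Thus, with $C$ independent of $R$,
\begin{equation}\label{poh}
\int_{\pa\Omega_R}|\pa_\rho u_R|^2\le\frac CR,\qquad\int_{\Omega_R}q(u_R)\le C,
\end{equation}
where $q(v):=\frac12|\pa_tv|^2+W(v)-\pa_t(S\circ v)\ge0$.

\emph{Step 2: local limits.} Let $R_k\to\infty$ and $x_k\in\overline\Omega_{R_k}$. We claim that a subsequence of $u_{R_k}(x_k+\cdot)$ converges locally uniformly either to a well or to $U(t)$ for some $U\in\cZ$.

If $\dist(x_k,\pa\Omega_{R_k})\to\infty$, the limit is an entire minimizer, and so it is one-dimensional by assumption. Its profile minimizes $J$ on every interval and has finite energy. Hence the limit is a well or has the form $U(x\cdot\nu)$ with $U\in\cZ$. In the latter case \eqref{equi} gives
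\[
q=\tfrac12|U'(x\cdot\nu)|^2(1-\nu_n)^2 .
\]
By \eqref{poh} this is integrable over $\R^{d+1}$, so $\nu=e_n$.

If the distance stays bounded, the limit $u_\infty$ solves \eqref{EL} in a half-space with vertical boundary. Its boundary value $w(t)$ is a connection or a well, and its normal derivative vanishes by \eqref{poh}. Extend $z=u_\infty-w$ by zero. Then $z\in W^{2,2}_{loc}$ and $|\Delta z|\le C|z|$, so $z=0$ by unique continuation \cite{Ar}. This proves the claim.

\emph{Step 3: the null-homotopy.} By \eqref{equi}, $S$ increases strictly along each connection. So $U_\theta$ meets $\{S=\sigma/2\}$ at a single point $\iota(\theta)$, which depends continuously on $\theta$. The map $\iota:\cM\to\R^m$ is injective. Indeed, if two connections meet on this level, then the first half of one followed by the second half of the other has energy $\sigma$. It is therefore a smooth solution of the ordinary differential equation, and the two connections agree up to translation. Thus $\iota(\cM)$ is a compact topological manifold in $\R^m$, and it is a retract of some neighbourhood $\mathcal N$.

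For small $\beta>0$ let $\psi(s)=(\beta-|s-\sigma/2|)^+$, and define the continuous map
\[
\Phi_R(y)=\frac{\int_\R u_R\,\psi(S(u_R))\,dt}{\int_\R\psi(S(u_R))\,dt},\qquad y\in\overline D_R .
\]
By \eqref{equi}, all values of $U_\theta$ in the band $\{|S-\sigma/2|\le\beta\}$ lie within $C\beta$ of $\iota(\theta)$. In particular $|\Phi_R(y)-\iota(f(y/R))|\le C\beta$ on $\pa D_R$. We claim that
\begin{equation}\label{near}
\limsup_{R\to\infty}\ \sup_{y\in\overline D_R}\dist\big(\Phi_R(y),\iota(\cM)\big)\le C\beta .
\end{equation}

Take $R_k\to\infty$ and $y_k\in\overline D_{R_k}$. Let $t_k$ be the first time at which $u_{R_k}(y_k,\cdot)$ enters the band. By Step 2, a subsequence of $u_{R_k}(y_k,t_k+\cdot)$ converges locally uniformly to a connection. Hence there is $L$ such that the fibre is above the band on $[t_k+L,t_k+L_k]$, with $L_k\to\infty$.

For large $k$ the fibre never returns to the band. Otherwise we apply Step 2 at the first return time. The limit is a connection with $S\ge\sigma/2+\beta$ on $(-\infty,0]$, which is impossible. So only the interval $[t_k,t_k+L]$ contributes to $\Phi_{R_k}(y_k)$, and \eqref{near} follows.

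Choose $\beta$ small and then $R$ large. Then $\Phi_R$ maps $\overline D_R$ into $\mathcal N$, and its boundary values are joined to $\iota\circ f$ by segments in $\mathcal N$. Composing with the retraction shows that $f$ is null-homotopic.
\end{proof}

\section{Polynomial potentials and undecidability}\label{s:poly}

Write $u=(\phi,v)\in\R\times\R^6$. Call a homogeneous polynomial $P\in\mathbb Q[v]$ of degree $k\ge1$ \emph{regular} if the set $X_P=\{\theta\in S^5:P(\theta)=0\}$ is nonempty and $\na P\ne0$ on it. By Euler's identity, $X_P$ is then a smooth hypersurface of $S^5$. Define
\[
\Psi(u)=\tfrac12\phi\,(3-|u|^2),\qquad
W_P(u)=\tfrac12|\na\Psi(u)|^2+P(v)^2+(1+|u|^2)^k(1-|u|^2)^2 .
\]

\begin{proposition}\label{poly}
If $P$ is regular, then $W_P$ satisfies H1--H3 with $a_\pm=(\pm1,0)$ and $\cM=X_P$.
\end{proposition}

\begin{proof}
On the unit sphere, $\na\Psi=(1-\phi^2,-\phi v)$. This field is tangent to the sphere and vanishes only at $a_\pm$, so $\{W_P=0\}=\{a_\pm\}$. The matrices $\na^2\Psi(a_\pm)=\mp\operatorname{diag}(3,1,\dots,1)$ are invertible, which gives H2. The leading term of $W_P$ is $|u|^{2k+4}$, which gives H1.

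For $U=(\phi,v)$ with limits $a_\pm$, completing the square gives
\[
J_\R(U)=2+\int_\R\Big(\tfrac12|U'-\na\Psi(U)|^2+P(v)^2+(1+|U|^2)^k(1-|U|^2)^2\Big)dt .
\]
The nonconstant orbits of $\na\Psi$ on the sphere are the translates of
\[
U_\theta(t)=(\tanh t,\ \theta\operatorname{sech}t),\qquad\theta\in S^5 .
\]
Hence $\sigma=2$, and the connections are the translates of $U_\theta$ with $\theta\in X_P$.

By the same formula, $z=(z_\phi,z_v)$ lies in the kernel of the second variation at $U_\theta$ exactly when
\[
z'=\na^2\Psi(U_\theta)z,\qquad U_\theta\cdot z=0,\qquad\na P(\theta)\cdot z_v=0 .
\]
The first two conditions define a space of dimension at most six. It contains $U_\theta'$ and the maps $(0,\eta\operatorname{sech}t)$ with $\eta\perp\theta$, so it is spanned by them. The third condition holds for $U_\theta'$, and it restricts $\eta$ to $T_\theta X_P$. This is H3.
\end{proof}

For example, $P=v_1^2+v_2^2+v_3^2-v_4^2-v_5^2-v_6^2$ gives $\cM=S^2\times S^2$. Changing the sign of $v_3^2$ gives $\cM=S^1\times S^3$.

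\begin{lemma}\label{groups}
There is an algorithm which, given a finite presentation of a group $\Gamma$, produces a regular $P$ such that $X_P$ is connected and $\pi_1(X_P)\cong\Gamma*\Gamma$.
\end{lemma}

\begin{proof}
We first show that such a polynomial exists. Embed the $2$-complex of the presentation in a small cap of $S^5$ that is disjoint from $\mathcal O=\{v_1^2+v_2^2+v_3^2\ge\frac12\}$. The complex has codimension three. So the boundary $X$ of a smooth regular neighbourhood is connected, and $\pi_1(X)=\Gamma$.

Join this neighbourhood to $\mathcal O$ by a thin tube, and add the antipodal image of the neighbourhood and the tube. We obtain a smooth domain that is invariant under $v\mapsto-v$. Its boundary is a connected sum of $\pa\mathcal O=S^2\times S^2$ and two copies of $X$, so it is connected with fundamental group $\Gamma*\Gamma$. Take an even defining function of this boundary, and approximate it in $C^1(S^5)$ by an even polynomial with rational coefficients. Multiplying the terms by powers of $|v|^2$ makes the polynomial homogeneous without changing it on $S^5$. If the approximation is close enough, the polynomial is regular and its zero set in $S^5$ is diffeomorphic to the given boundary.

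To find $P$, enumerate the homogeneous polynomials with rational coefficients. For each of them one can decide regularity and compute a triangulation of $X_P$ \cite{BPR}. From the triangulation one decides connectedness and reads off a presentation of $\pi_1(X_P)$. Search, for all these presentations in parallel, for a sequence of Tietze transformations leading to the standard presentation of $\Gamma*\Gamma$. By the existence statement, this search terminates.
\end{proof}

\begin{proof}[Proof of Corollary \ref{undec}]
Given a finite presentation of $\Gamma$, compute $P$ by Lemma \ref{groups}. By Proposition \ref{poly} and Theorem \ref{main}, the polynomial $W_P$ satisfies H1--H3 and $(\mathrm{DG}_2)$, and it satisfies $(\mathrm{DG}_3)$ if and only if $\Gamma$ is trivial. By the Adian--Rabin theorem \cite{Rabin}, no algorithm decides whether a finitely presented group is trivial.
\end{proof}

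\end{document}
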